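\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\renewcommand{\Re}{\mathop{\rm Re}\nolimits}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\E}{{\bf E}}
\newcommand{\PP}{{\bf P}}
\newcommand{\cD}{{\cal D}}
\newcommand{\cP}{{\cal P}}
\newcommand{\cW}{{\cal W}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cK}{{\cal K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\strela}{\rightharpoonup}
\newcommand{\dist}{\mathop{\rm dist}\nolimits}
\newcommand{\meas}{\mathop{\rm meas}\nolimits}
\newcommand{\var}{{\rm var}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title{The limit of small viscosity for stationary measures of the randomly forced KdV equation}
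\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the KdV equation on the circle with viscosity and a random force:
$$
(*)\qquad u_t+u_{xxx}-6uu_x=\nu u_{xx}+\sqrt\nu\,\langle\text{random force}\rangle .
$$
The force is white in time, smooth in $x$, and excites all Fourier modes. Its size and the decay of its spectrum are otherwise arbitrary. We prove that the stationary measure of $(*)$ converges, as $\nu\to0$, to an invariant measure of KdV. Previously this was known only along subsequences. The law of every smooth solution converges to the same measure when $\nu\to0$ and $\nu t\to\infty$, and the averaging principle for the KdV actions holds uniformly in time. The main step is to show that the effective equation for $(*)$ is exponentially mixing in total variation. For this we use three-wave interactions to transport the noise from the first mode to all the others.
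\end{abstract}

\section{Introduction}
\subsection{Equations}
We study the damped-driven KdV equation
\be\label{kdv}
u_t+u_{xxx}-6uu_x=\nu u_{xx}+\sqrt\nu\,\frac{d}{dt}\sum_{s\in\Z\setminus\{0\}}b_s\beta_s(t)e_s(x),
\qquad \int u\,dx=0,
\ee
where $x\in\R/2\pi\Z$ and $0<\nu\le1$. Here $e_j=2\cos jx$ and $e_{-j}=-2\sin jx$ for $j\ge1$, and the $\beta_s$ are independent standard Wiener processes. We always assume that the real numbers $b_s$ satisfy
\be\label{b}
b_s\ne0\quad\forall\, s,\qquad \sum_s|s|^{2m}b_s^2<\infty\quad\forall\, m.
\ee
We identify $u=\sum_{j\ge1}(u_je^{ijx}+\bar u_je^{-ijx})$ with the sequence $(u_j,\ j\ge1)$. We denote by $h^m$ the real Hilbert space of complex sequences with the norm
$$
|u|_m^2=\sum_{j\ge1}j^{2m}|u_j|^2,
$$
and by $h^\infty=\bigcap h^m$ the Fr\'echet space of smooth functions. The vectors $e_s$ form an orthonormal basis of $h^0$. In the slow time $\tau=\nu t$ the equation reads
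\be\label{slow}
du=\nu^{-1}V(u)\,d\tau-\Lambda u\,d\tau+b\,d\beta ,
\ee
where $V(u)=-u_{xxx}+6uu_x$, $(\Lambda u)_j=j^2u_j$, $be_s=b_se_s$, and $\beta$ is a cylindrical Wiener process in $h^0$. Its solutions are denoted $u^\nu(\tau)$. The equation is well posed in $h^\infty$ and has there a stationary measure $\mu^\nu$, see \cite{KPi}. This measure is known to be unique, but we do not use that.

Because of the factor $\sqrt\nu$, the family $\{\mu^\nu\}$ is tight and its limit points as $\nu\to0$ are invariant for KdV. The same scaling in the 2d Navier--Stokes system gives the Eulerian limit, see \cite{KS} (and \cite{SW} for recent work on a finite-dimensional effective model). The limiting Hamiltonian equations have many invariant measures, and the basic question is whether weak damping and driving select one of them. Kuksin and Piatnitski \cite{KPi} proposed \eqref{kdv}, \eqref{b} as a model for this problem. They proved averaging for the KdV actions along subsequences $\nu_n\to0$, and showed that the KdV angles are uniformly distributed under each limit point of $\{\mu^\nu\}$. Kuksin \cite{K10} then found a well posed effective equation which identifies the limiting dynamics of the actions on bounded intervals of slow time.

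These works leave open whether the effective equation has only one stationary measure and whether $\lim_{\nu\to0}\mu^\nu$ exists; see also the survey \cite{HK14}. To our knowledge both questions have remained open. The later theorems on averaging uniformly in time, in \cite{HK24} for perturbed linear PDEs and in \cite{HKP} for finite-dimensional integrable systems, take mixing of the effective equation as a hypothesis. The ergodic results of \cite{GMR} concern KdV with a fixed linear damping. In this paper we answer both questions under the sole assumption \eqref{b}.

\subsection{Effective equation and main results}
We use the method by which Kuksin and Maiocchi \cite{KM} treated the quasi-geostrophic equation with small Rossby number. They remove the fast rotation by the interaction representation, average the resulting equation, and deduce convergence of stationary statistics from mixing of the averaged system. For KdV the frequencies depend on the solution, so we rotate by their time integrals.

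Let $v=\Psi(u)$ be the Birkhoff coordinates (Section~\ref{s_B}), in which KdV becomes $\dot v_j=iW_j(v)v_j$. The torus $\T^\infty$, with Haar measure $d\theta$, acts by the rotations $(\Phi_\theta v)_j=e^{i\theta_j}v_j$. The frequencies $W_j$ depend only on the vector of actions $I(v)=(\frac12|v_j|^2,\ j\ge1)$. By Ito's formula, $v^\nu=\Psi(u^\nu)$ solves
\be\label{veq}
dv=\nu^{-1}\big(iW_j(v)v_j\big)_{j\ge1}d\tau+\big(-\Lambda v+Q(v)\big)d\tau+B(v)\,d\beta ,
\ee
with $Q$ and $B$ given in \eqref{QB}. We set
\be\label{a}
\theta^\nu(\tau)=\nu^{-1}\int_0^\tau W(v^\nu(s))\,ds,\qquad a^\nu(\tau)=\Phi_{-\theta^\nu(\tau)}v^\nu(\tau).
\ee
Then $I(a^\nu)=I(v^\nu)$, and
\be\label{aeq}
da^\nu=\big(-\Lambda a^\nu+\Phi_{-\theta^\nu}Q(\Phi_{\theta^\nu}a^\nu)\big)d\tau+\Phi_{-\theta^\nu}B(\Phi_{\theta^\nu}a^\nu)\,d\beta .
\ee
Averaging the drift and the covariance in $\theta$, we get the {\it effective equation}
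\be\label{eff}
da=\big(-\Lambda a+\bar Q(a)\big)d\tau+\bar B(a)\,d\cW .
\ee
Here $\cW$ is a cylindrical Wiener process in the space $L^2(\T^\infty;h^0)$, whose norm is denoted $\|\cdot\|$, and
$$
\bar Q(v)=\int\Phi_{-\theta}Q(\Phi_\theta v)\,d\theta,\qquad
\bar B(v)\xi=\int\Phi_{-\theta}B(\Phi_\theta v)\xi(\theta)\,d\theta .
$$
Up to notation, this is the equation of \cite{K10}.
\medskip

\noindent{\bf Theorem 1.} Assume \eqref{b}. Then

\noindent i) Equation \eqref{eff} has a unique stationary measure $m^0$ in $h^\infty$. This measure is rotation invariant, and its support in $h^3$ is the whole space. There is $c>0$ such that every solution with non-random $a(0)\in h^\infty$ satisfies
$$
\|\cD(a(\tau))-m^0\|_\var\le C(a(0))\,e^{-c\tau}.
$$

\noindent ii) The measure $\mu^0=\Psi^{-1}\circ m^0$ is invariant for KdV, and
$$
\mu^\nu\strela\mu^0\quad\text{in $h^\infty$ as}\quad\nu\to0 .
$$

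\noindent iii) For any initial data $u_0\in h^\infty$ we have $\cD(u^\nu(\tau))\strela\mu^0$ in $h^\infty$ when $\nu\to0$ and $\tau\to\infty$, with no relation between the two limits.

\noindent iv) If $u^\nu(0)=u_0\in h^\infty$ and $a(0)=\Psi(u_0)$, then
$$
\sup_{\tau\ge0}\ \dist\big(\cD(I(v^\nu(\tau))),\cD(I(a(\tau)))\big)\to0\quad\text{as}\quad\nu\to0 .
$$
Here $\dist$ is the Lipschitz-dual distance for the norm $\sum j^{2m}|I_j|$, with any $m$.
\medskip

Assertion iii) concerns the whole solution, and not only its actions. We obtain no rate of convergence in $\nu$, and we do not treat forces for which some $b_s$ vanish.

In \cite{KM} the effective equation is mixing because it splits into finite-dimensional systems. Equation \eqref{eff} has no such splitting. Its noise is multiplicative, and its coefficients contain derivatives of $\Psi$, for which we have no useful bounds at infinity. This obstructs the usual asymptotic coupling, which has to survive all large excursions of a solution. Instead we make two solutions coincide in a short time, while they stay near the origin. For that the effective noise in the first $N$ modes should be much stronger than $e^{-N^2}$, which \eqref{b} does not guarantee.

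The missing noise comes from the nonlinearity of $\Psi$. After averaging, the force applied to the first mode drives each pair of modes $(j-1,j)$ by its own independent noise, with a coefficient which we control uniformly in $j$. We show that most of the time this allows one to steer the first $N$ modes at the cost $e^{CN\log N}$. The viscosity beats this cost.

Several ingredients come from elsewhere. The averaging scheme goes back to Khasminskii \cite{Kh}, and the use of the noise to rule out resonances is from \cite{KPi}. We give a short proof of the finite-time averaging, whose consequence for the actions is the theorem of \cite{K10}, because we need it for the process $a^\nu$ and without growth assumptions on $\Psi$. Coupling by a feedback and the Girsanov theorem follows \cite{O,BKS}. The dyadic increase of the number of controlled modes is borrowed from Lebeau and Robbiano \cite{LR}. Propagation of noise through triads is familiar from \cite{HM}.
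\medskip

\noindent{\bf Notation and Agreement.} $\cD(\cdot)$ is the law of a random variable, $\strela$ is weak convergence, and $\|\mu-\mu'\|_\var=\sup_A|\mu(A)-\mu'(A)|$. Filtrations satisfy the usual conditions, and initial data are independent of the noise. Analytic means real-analytic.

\noindent{\it Vectors.} The letter $k$ denotes an integer sequence with finitely many non-zero terms. The projection on the modes $j\le N$ is $\Pi_N$, the scalar product of $h^m$ is $\langle\cdot,\cdot\rangle_m$, and $O^m_R=\{|v|_m\le R\}$.

\noindent{\it Hamiltonian fields.} For a real function $F$ we define $\nabla_jF\in\C$ by $dF=\Re\sum\overline{\nabla_jF}\,dv_j$, and set $X_F=(ij\nabla_jF,\ j\ge1)$. Up to a constant factor, $X_F$ is the Hamiltonian field of $F$ for the Poisson structure of KdV.

\section{Preliminaries}
\subsection{Birkhoff coordinates}\label{s_B}
We use the following known results. We have rescaled the circle, and multiplied each complex Birkhoff coordinate by a constant so that $d\Psi(0)={\rm id}$.

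\begin{theorem}\label{tB}
There is a map $\Psi$ with the following properties.

\noindent a) {\rm(\cite{KaP}; \cite{KMT} for $m=-1$.)} For each integer $m\ge-1$ it is an analytic diffeomorphism of $h^m$. It preserves the Poisson structure, $\Psi(0)=0$ and $d\Psi(0)={\rm id}$.

\noindent b) {\rm(\cite{KST}; see \cite{KPe} for the local version.)} For each integer $m\ge0$ the map $K=\Psi-{\rm id}$ is analytic from $h^m$ to $h^{m+1}$.

\noindent c) {\rm(\cite{KaP}.)} It transforms KdV to the system $\dot v_j=iW_j(v)v_j$. Each $W_j$ is a rotation invariant analytic function on $h^1$, and $W_j(v)=j^3-6|v_j|^2/j+O(|v|_1^4)$.

\noindent d) {\rm(\cite{KaP}.)} The classical KdV integrals $|u|_0^2$ and $J_m(u)$, $m\ge1$, are rotation invariant functions of $v=\Psi(u)$. Here $J_m(u)-|u|_m^2$ is a finite linear combination of integrals $\int\prod_{i=1}^r\partial_x^{\alpha_i}u\,dx$ with $r\ge3$, $\alpha_i\le m-1$ and $\sum\alpha_i=2m+4-2r$.
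\end{theorem}

By c), the function $k\cdot W$ is non-constant for each $k\ne0$.

\subsection{A priori estimates}
The next lemma is a version of the estimates in \cite{KPi}.

\begin{lemma}\label{l_apr}
For each $m\ge1$ there are constants $c,C>0$ and a continuous function $F_m(u)\ge1+\frac12|u|_m^2$ on $h^m$ such that $G_m=F_m\circ\Psi^{-1}$ is rotation invariant and, for all $\nu$ and non-random $u_0\in h^\infty$,
\begin{gather}
\E F_m(u^\nu(\tau))\le e^{-c\tau}F_m(u_0)+C,\label{ap1}\\
\PP\{\sup_{\tau\le T}F_m(u^\nu(\tau))\ge R\}\le (F_m(u_0)+CT)/R.\label{ap2}
\end{gather}
\end{lemma}
\begin{proof}
On integrals of KdV the generator of \eqref{slow} acts as the operator $LF=-dF(u)\Lambda u+\frac12\sum b_s^2\,d^2F(u)(e_s,e_s)$. If $r\ge2$ and all $\alpha_i\le n-1$, the H\"older and Gagliardo--Nirenberg inequalities give
$$
\int\prod_{i=1}^r|\partial_x^{\alpha_i}u|\,dx\le C|u|_n^\kappa|u|_0^{r-\kappa},\qquad
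\kappa=\frac1n\Big(\sum\alpha_i+\frac r2-1\Big).
$$
For the non-quadratic terms of $J_m$ we take $n=m$ and get $\kappa\le(2m-\frac32)/m<2$. For those of $dJ_m(u)\Lambda u$ we integrate by parts at most once, take $n=m+1$, and get $\kappa\le(2m+\frac12)/(m+1)<2$. The Ito terms contain two factors fewer, so they obey the same bound or are at most linear in $|u|_m$. Thus, with $Y=1+|u|_0^2$ and a suitable $p\ge1$,
$$
\big|J_m-|u|_m^2\big|\le\tfrac12|u|_m^2+CY^p,\qquad LJ_m\le-|u|_{m+1}^2+CY^p .
$$
Also $LY^p\le-pY^p+C$. So $F_m=J_m+C_mY^p$ with a large $C_m$ satisfies $LF_m\le-cF_m+C$. Both estimates follow, the second from the maximal inequality for non-negative supermartingales.
\end{proof}

The sets $\{G_m\le R_m\ \forall\,m\}$ are compact in $h^\infty$. The set $\{G_6\le R\}$ is bounded in $h^5$, being the $\Psi$-image of a precompact subset of $h^5$. Applying \eqref{ap1} to $F_m\wedge R$ by Jensen's inequality and letting first $\tau$ and then $R$ go to infinity, we get
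\be\label{ap3}
\sup_\nu\int F_m\,d\mu^\nu<\infty\qquad\forall\,m.
\ee

\subsection{Study of the three-wave interactions}
Let $U(v)\in\C$ be the first Fourier coefficient of $\Psi^{-1}(v)$. Consider its harmonics
$$
f_j(v)=\int U(\Phi_\theta v)\,e^{-i(\theta_j-\theta_{j-1})}\,d\theta,\qquad j\ge1 .
$$
Here and below we agree that $\theta_0=0$ and that the coordinate $v_0$ equals $1$.

\begin{lemma}\label{l_triad}
There are $r_0,C>0$ such that in the ball $O^{-1}_{r_0}$, for all $j,l\ge1$,
$$
f_j=c_j\,g_j(v)\,v_j\bar v_{j-1},\qquad c_1=1,\qquad c_j=\frac2{j(j-1)}\quad(j\ge2),
$$
where the functions $g_j$ are analytic and
$$
|g_j-1|\le\tfrac12,\qquad dg_j=\sum_lg_{jl}\,d|v_l|^2,\qquad |g_{jl}|+{\rm Lip}(g_{jl})\le Cl^{-2}.
$$
\end{lemma}
\begin{proof}
The coefficient of $v_1$ in the Taylor series of $U$ is $1$. For $j\ge2$ let $c_j$ be the coefficient of $v_j\bar v_{j-1}$. KdV gives $\dot u_1=iu_1+3i(u^2)_1$, while $\dot v_l=il^3v_l$ up to cubic terms. Comparing the coefficients of $v_j\bar v_{j-1}$ we find $(j^3-(j-1)^3)c_j=c_j+6$. This is the stated value.

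By Theorem~\ref{tB}a) with $m=-1$, the function $U$ extends to a bounded holomorphic function of $(z,w)=(v,\bar v)$ in a complex ball
$$
{\cal O}=\Big\{\sum l^{-2}(|z_l|^2+|w_l|^2)<R^2\Big\}.
$$
The rotations $(z,w)\mapsto(\Phi_\theta z,\Phi_{-\theta}w)$ preserve ${\cal O}$, so the $f_j$ are uniformly bounded there. They multiply $f_j$ by $e^{i(\theta_j-\theta_{j-1})}$. Hence $f_j=c_jg_jz_jw_{j-1}$, where $g_j$ is holomorphic and rotation invariant, and $g_j(0)=1$.

Take a point of $\frac12{\cal O}$ and let two of its coordinates vary in the bidisc $|z_j|\le Rj/2$, $|w_{j-1}|\le R(j-1)/2$ (one coordinate if $j=1$). We remain in ${\cal O}$. The maximum principle gives $|c_jg_j|\le Cj^{-2}$. Since $c_j\ge j^{-2}$, the functions $g_j$ are bounded in $\frac12{\cal O}$ {\it uniformly in} $j$.

By the invariance, $g_j$ depends on $(z_l,w_l)$ only through $t=z_lw_l$. Let $g_{jl}=\partial g_j/\partial t$. At a point of $\frac14{\cal O}$ we have $|t|<R^2l^2/32$, and every value $|t|<R^2l^2/16$ is attained inside $\frac12{\cal O}$ without changing the other coordinates. Cauchy's estimate gives $|g_{jl}|\le Cl^{-2}$ in $\frac14{\cal O}$, and then the Lipschitz bound in $\frac18{\cal O}$. Integrating $dg_j$ along rays we get $|g_j(v)-1|\le C|v|_{-1}^2$.
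\end{proof}

\subsection{Averaging with varying frequencies}
\begin{lemma}\label{l_av}
Let $x_n\to x$ in $C([0,T];h^\infty)$, $0<\eps_n\to0$, and $\theta_n(\tau)=\eps_n^{-1}\int_0^\tau W(x_n(s))\,ds$. Assume that for each $k\ne0$ we have $k\cdot W(x(s))\ne0$ for a.a.\ $s$. Then for any continuous function $\vp$ on $[0,T]\times h^\infty\times\T^\infty$, uniformly in $\tau\le T$,
$$
\int_0^\tau\vp(s,x_n(s),\theta_n(s))\,ds\to\int_0^\tau\!\!\int\vp(s,x(s),\theta)\,d\theta\,ds .
$$
\end{lemma}
\begin{proof}
By uniform continuity on compact sets we may replace $x_n$ by $x$ in the second argument. By the Stone--Weierstrass theorem it then suffices to consider $\vp=g(s)e^{ik\cdot\theta}$ with $k\ne0$. The functions $w_n=k\cdot W(x_n)$ converge uniformly to $w=k\cdot W(x)$. As $w\ne0$ a.e., the products $hw$ with $h\in C^1$ are dense in $L^1(0,T)$. Since $w_ne^{ik\cdot\theta_n}=-i\eps_n\frac d{ds}e^{ik\cdot\theta_n}$, an integration by parts yields
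$$
\Big|\int_0^\tau ge^{ik\cdot\theta_n}ds\Big|\le\|g-hw_n\|_{L^1}+C(h)\eps_n .
$$
We let $n\to\infty$ and then minimise over $h$.
\end{proof}

\section{Averaging for equation \eqref{slow}}
\subsection{Properties of the effective equation}\label{s_prop}
With $u=\Psi^{-1}(v)$, the coefficients in \eqref{veq} are
\be\label{QB}
Q(v)=\Lambda K(u)-dK(u)\Lambda u+\frac12\sum_sb_s^2\,d^2K(u)(e_s,e_s),\qquad B(v)=d\Psi(u)\,b .
\ee
By Theorem~\ref{tB}, for $m\ge3$ the map $Q$ is analytic from $h^m$ to $h^{m-1}$, and $B$ is analytic from $h^m$ to the space of Hilbert--Schmidt operators $h^0\to h^m$. The covariance $\bar B\bar B^*(v)$ is the $\theta$-average of $\Phi_{-\theta}BB^*(\Phi_\theta v)\Phi_\theta$.

By a solution of \eqref{eff} we mean a weak solution with continuous trajectories in $h^\infty$. The drift and the covariance are equivariant, so rotations send solutions to solutions.

For $R\ge0$ the ball $O^5_R$ is convex, rotation invariant and compact in $h^3$. Let $D_R$ be its closed $r$-neighbourhood in $h^3$. We choose $r=r(R)\in(0,1]$ so small that the maps $Q$ and $B$ (with $m=3$), and the operators
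$$
d\Psi(u),\ d\Psi(u)^{-1}:h^3\to h^3,\qquad dK(u):h^3\to h^4,
$$
are bounded on $D_R$ together with their first two derivatives in $v$. Then $\bar Q:D_R\to h^2$ is bounded and Lipschitz. So is $\bar B$ in the Hilbert--Schmidt norm, because
$$
\|\bar B(v)-\bar B(v')\|_{HS}^2=\int\|B(\Phi_\theta v)-B(\Phi_\theta v')\|_{HS}^2\,d\theta .
$$
Let $\pi:h^3\to D_R$ be the nearest point projection. The {\it truncated equation}
\be\label{tr}
dx=\big(-\Lambda x+\bar Q(\pi x)\big)d\tau+\bar B(\pi x)\,d\cW
\ee
has a unique strong solution, continuous in $h^3$, and Ito's formula holds for $|x|_3^2$. This is the standard variational theory for the triple $h^4\subset h^3\subset h^2$, see \cite{LiR}.

A solution of \eqref{eff} coincides with the solution of \eqref{tr}, having the same data and noise, until it leaves $D_R$. Its trajectories are bounded in $h^5$ on $[0,T]$. So its law on $[0,T]$ is the limit in variation, as $R\to\infty$, of the laws for \eqref{tr}. Hence solutions of \eqref{eff} are unique in law. Their existence is proved next, and the same approximation then shows that they form a Markov family in $h^\infty$. We denote its transition function by $\cP_\tau(x,\cdot)$.

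\subsection{Averaging theorem for the initial-value problem}
\begin{theorem}\label{t_av}
Let $\nu_n\to0$ and $\cD(v^{\nu_n}(0))\strela\lambda$ in $h^\infty$. Then \eqref{eff} has a solution $a$ with $\cD(a(0))=\lambda$, and $\cD(a^{\nu_n})\strela\cD(a)$ in $C([0,T];h^\infty)$ for each $T$. If $f\not\equiv0$ is an analytic function on $h^1$, then a.s.
\be\label{nonres}
f(a(\tau))\ne0\quad\text{for a.a. }\tau.
\ee
\end{theorem}
\begin{proof}
We write $\nu$ for $\nu_n$.

{\it Step 1: tightness.} Fix $T$ and $\kappa>0$. By \eqref{ap2} there is a compact set $\cK=\{G_m\le R_m\ \forall m\}$ such that the exit time $\sigma$ of $a^\nu$ from $\cK$ satisfies $\PP\{\sigma\le T\}\le\kappa$ for all $\nu$. Before $\sigma$ the coefficients of \eqref{aeq} are bounded in each $h^m$, uniformly in $\nu$. So fourth moments of the increments of the stopped process are $O(|\tau-\tau'|^2)$, and the laws of $a^\nu$ are tight. Let $a$ be a limit in law along a subsequence.

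{\it Step 2: proof of \eqref{nonres}.} Let $g$ be analytic on $h^1$. The drift of $g(a^\nu)$ is a continuous function of $(a^\nu,\theta^\nu)$. Its quadratic variation has the density $q_g(a^\nu,\theta^\nu)$, where
\be\label{qg}
q_g(a,\theta)=\sum_sb_s^2\big(dg(a)\Phi_{-\theta}\,d\Psi(u)e_s\big)^2,\qquad u=\Psi^{-1}(\Phi_\theta a).
\ee
Since all $b_s\ne0$ and $d\Psi(u)$ is invertible, the continuous function $p_g(a)=1\wedge\min_\theta q_g(a,\theta)$ is positive wherever $dg\ne0$.

Take $\psi\in C_0^\infty(\R)$ with $\psi\ge0$, $\psi(0)=1$, and a function $\vp_\eps$ with $\vp_\eps''=\psi(\cdot/\eps)$, $|\vp_\eps'|\le C\eps$. Ito's formula for $\vp_\eps(g(a^\nu))$, stopped at $\sigma$, gives
$$
\E\int_0^T\psi(g(a^\nu)/\eps)\,p_g(a^\nu)\,d\tau\le C(\cK)\eps+CT\kappa .
$$
We let $\nu\to0$, then $\eps\to0$, and then $\kappa\to0$. It follows that a.s.\ the process $a$ spends zero time in the set $\{g=0,\ dg\ne0\}$.

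Apply this to the countably many partial derivatives $g$ of $f$, of all orders, along the vectors $e_s$. At a zero of $f$ the Taylor series of $f$ is non-trivial. If $n$ is the least order of a non-vanishing partial derivative there, then some derivative $g$ of order $n-1$ has $g=0$ and $dg\ne0$ at this point. This proves \eqref{nonres}.

{\it Step 3: identification of the limit.} Let $\vp$ be a polynomial of degree at most two in finitely many real coordinates. By \eqref{aeq},
$$
M^\nu(\tau)=\vp(a^\nu(\tau))-\vp(a^\nu(0))-\int_0^\tau{\cal L}\vp(a^\nu,\theta^\nu)\,ds
$$
is a continuous local martingale, for a suitable continuous function ${\cal L}\vp$ on $h^\infty\times\T^\infty$. The $\theta$-average of ${\cal L}\vp$ is $\bar{\cal L}\vp$, where $\bar{\cal L}$ is the generator of \eqref{eff}.

Note that $\theta^\nu=\nu^{-1}\int W(a^\nu)\,ds$ is a function of the trajectory $a^\nu$. We use the Skorokhod representation, relation \eqref{nonres} with $f=k\cdot W$, and Lemma~\ref{l_av}. They show that $(a^\nu,M^\nu)$ converges in law to $(a,M)$, where
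$$
M(\tau)=\vp(a(\tau))-\vp(a(0))-\int_0^\tau\bar{\cal L}\vp(a)\,ds .
$$
A limit in law of continuous local martingales is a local martingale in the filtration of the limiting process (\cite{JS}, Section~IX.1). So $a$ solves the martingale problem for \eqref{eff}, and by the representation theorem (\cite{DZ}, Theorem~8.2) it is a weak solution. Uniqueness in law implies that the whole sequence converges.
\end{proof}

Every solution of \eqref{eff} arises as such a limit, so it satisfies \eqref{nonres}. Since $G_m(a^\nu)=F_m(u^\nu)$, estimate \eqref{ap1} and Fatou's lemma give
\be\label{lyap}
\int G_m(v)\,\cP_\tau(x,dv)\le e^{-c\tau}G_m(x)+C .
\ee

\subsection{Mixing for the effective equation}
The main work is contained in the following lemma, proved in Section~\ref{s_proof}.

\begin{lemma}\label{l_main}
For each $R$ there are $T,q>0$ such that
$$
\|\cP_T(x,\cdot)-\cP_T(y,\cdot)\|_\var\le1-q\qquad\forall\,x,y\in h^\infty\cap O^5_R .
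$$
\end{lemma}

Harris' theorem (\cite{HMS}, Theorem 1.5) says that a Markov semigroup which has a Lyapunov function as in \eqref{lyap}, and satisfies such an inequality on each of its sublevel sets, has a unique stationary measure and converges to it exponentially. The sublevel sets of $G_6$ are bounded in $h^5$, so we get

\begin{theorem}\label{t_mix}
Equation \eqref{eff} has a unique stationary measure $m^0$, and
$$
\|\cP_\tau(x,\cdot)-m^0\|_\var\le Ce^{-c\tau}G_6(x),\qquad x\in h^\infty .
$$
\end{theorem}

By uniqueness, $m^0$ is rotation invariant. It charges every ball of $h^3$ by Lemma~\ref{l_reach} below. This proves assertion i) of Theorem~1.

\subsection{Averaging for large times and for stationary solutions}
Consider the rotation invariant set
$$
\cN=\{v\in h^\infty:\ k\cdot W(v)=0\ \text{ or }\ d(k\cdot W)(v)=0\ \text{ for some }k\ne0\}.
$$
Applying \eqref{nonres} to a stationary solution, with $f$ equal to $k\cdot W$ or to one of its non-trivial partial derivatives, we find that $m^0(\cN)=0$. We now show that outside $\cN$ the noise randomises the angles in slow time of order $\nu^{2/3}$.

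Below we take $\nu_n\to0$, $\tau_n\to\infty$, and initial data such that
\be\label{adm}
\sup_n\E F_m(u^{\nu_n}(0))<\infty\qquad\forall\,m .
\ee
By \eqref{ap1}, the laws of $v^{\nu_n}(\tau)$, $n\ge1$, $\tau\ge0$, form a tight family in $h^\infty$.

\begin{lemma}\label{l_ang}
If $\cD(v^{\nu_n}(\tau_n))\strela\mu$ and $\mu(\cN)=0$, then $\mu$ is rotation invariant.
\end{lemma}
\begin{proof}
It suffices to show that $\int g\,d\mu=0$ for each bounded continuous $g$ such that $g\circ\Phi_\theta=e^{ik\cdot\theta}g$ with $k\ne0$. Let $f=k\cdot W$ and $\bar q(x)=\int q_f(x,\theta)\,d\theta$, see \eqref{qg}. This function is rotation invariant and positive outside $\cN$. Fix $A>0$, write $\nu=\nu_n$, and set $\delta=A\nu^{2/3}$.

First consider solutions which start from non-random points $x_n\to x\notin\cN$. We claim that
\be\label{claim}
\limsup|\E g(v^\nu(\delta))|\le\sup|g|\;e^{-A^3\bar q(x)/6}.
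\ee
Indeed, $g(v^\nu(\delta))=e^{ik\cdot\theta^\nu(\delta)}g(a^\nu(\delta))$. By Step 1 above, $a^\nu\to x$ uniformly on $[0,\delta]$, in probability. Further,
$$
k\cdot\theta^\nu(\delta)=\nu^{-1}\delta f(x_n)+\nu^{-1}\int_0^\delta(\delta-s)\,d\big[f(a^\nu(s))\big].
$$
The first term is not random. The drift contributes $O(\delta^2/\nu)=o(1)$ to the second one, in probability. The remaining stochastic integral has the quadratic variation
$$
A^3\int_0^1(1-t)^2q_f\big(a^\nu(\delta t),\theta^\nu(\delta t)\big)\,dt .
$$
By Lemma~\ref{l_av} with $\eps_n=\nu/\delta\to0$, it tends in probability to the constant $A^3\bar q(x)/3$. So the stochastic integral is asymptotically Gaussian with this variance, and \eqref{claim} follows.

Along a subsequence, $\cD(v^\nu(\tau_n-\delta))\strela\mu'$. By Step 1 the actions change by $o(1)$ in time $\delta$, so $I\circ\mu'=I\circ\mu$. In particular $\mu'(\cN)=0$. The Markov property, the Skorokhod representation and \eqref{claim} yield
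$$
\Big|\int g\,d\mu\Big|\le\sup|g|\int e^{-A^3\bar q/6}\,d\mu .
$$
It remains to let $A\to\infty$.
\end{proof}

\begin{theorem}\label{t_lim}
If $\nu_n\to0$, $\tau_n\to\infty$ and \eqref{adm} holds, then $\cD(u^{\nu_n}(\tau_n))\strela\mu^0$ in $h^\infty$.
\end{theorem}
\begin{proof}
Let $\mu$ be a limit point of the laws $\cD(v^{\nu_n}(\tau_n))$. Fix $T$. Along a further subsequence $\cD(v^{\nu_n}(\tau_n-T))\strela\lambda$, where $\int G_6\,d\lambda\le C$ with $C$ independent of $T$. We apply Theorem~\ref{t_av} from the time $\tau_n-T$ and find that $I\circ\mu=I\circ(\lambda\cP_T)$. By Theorem~\ref{t_mix},
$$
\|I\circ\mu-I\circ m^0\|_\var\le Ce^{-cT}.
$$
As $T$ is arbitrary, $I\circ\mu=I\circ m^0$. Hence $\mu(\cN)=0$, and $\mu$ is rotation invariant by Lemma~\ref{l_ang}. A rotation invariant measure is determined by the law of the actions, so $\mu=m^0$.
\end{proof}

We can now finish the proof of Theorem~1. Assertion iii) is a special case of Theorem~\ref{t_lim}. For ii) we apply that theorem to stationary solutions, using \eqref{ap3}. The measure $\mu^0$ is invariant for KdV since $m^0$ is a mixture of Haar measures on the tori $\{I={\rm const}\}$. To get iv) it suffices to check that the distance tends to zero along any sequences $\nu_n\to0$ and $\tau_n\to\tau\in[0,\infty]$. For $\tau<\infty$ this follows from Theorem~\ref{t_av}. For $\tau=\infty$ both laws converge to $I\circ m^0$, by Theorems~\ref{t_mix} and~\ref{t_lim}.

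\section{Proof of Lemma~\ref{l_main}}\label{s_proof}
We establish two statements.

\begin{lemma}\label{l_reach}
For any $R,\delta>0$ there is $q>0$ such that
$$
\cP_1(x,\{v:|v-x'|_3<\delta\})\ge q\qquad\forall\,x\in h^\infty\cap O^5_R,\quad x'\in O^5_R .
$$
\end{lemma}

\begin{lemma}\label{l_loc}
There are $\delta,t_0>0$ such that $\|\cP_{t_0}(x,\cdot)-\cP_{t_0}(y,\cdot)\|_\var\le\frac12$ for all $x,y\in h^\infty\cap O^3_\delta$.
\end{lemma}

Two independent solutions issued from $O^5_R$ are both in $O^3_\delta$ at time $1$ with probability at least $q^2$. So these lemmas imply Lemma~\ref{l_main}, with $T=1+t_0$ and $q^2/2$ in place of $q$.

Both proofs use the controlled equation
\be\label{ctr}
dy=\big(-\Lambda y+\bar Q(\pi y)\big)d\tau+\bar B(\pi y)(d\cW+\xi\,d\tau).
\ee
Suppose that $\xi$ is adapted and $\int\|\xi\|^2d\tau\le\kappa$ a.s., for a constant $\kappa$. By Girsanov's theorem $y$ solves \eqref{tr} under a measure $\PP'=Z\,\PP$, where $\E Z^2\le e^\kappa$ and $\E Z^{-1}\le e^\kappa$. Therefore, for any event ${\cal E}$,
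\be\label{girs}
\PP'({\cal E})\ge e^{-\kappa}\PP({\cal E})^2,\qquad\|\PP'-\PP\|_\var\le(e^\kappa-1)^{1/2}.
\ee

We also need a simple inequality. Let $\rho=y-x\in h^4$, $w=\Pi_N\rho$, $\chi\in\{0,1\}$, and let $e$ be a vector with $|e|_3\le\frac18|w|_3$. Then
\be\label{feed}
2\big\langle-\Lambda\rho+\bar Q(\pi y)-\bar Q(\pi x)-\chi N^2(w+e),\rho\big\rangle_3\le(C-\chi N^2)|\rho|_3^2 ,
\ee
with $C$ independent of $N$. Indeed, the left-hand side is at most
$$
-\tfrac32|\rho|_4^2+C|\rho|_3^2-2\chi N^2|w|_3^2+\tfrac14\chi N^2|\rho|_3^2,
$$
and $|\rho|_4^2\ge N^2|\rho-w|_3^2$.

\subsection{Proof of Lemma~\ref{l_reach}}
We truncate outside $D_R$ and may assume that $\delta<r(R)$. For $v\in D_R$ and $w\in\Pi_Nh^3$ define the control
$$
\big(\Xi(v)w\big)(\theta)=b^{-1}\Pi_N\,d\Psi(u)^{-1}\Phi_\theta w,\qquad u=\Psi^{-1}(\Phi_\theta v).
$$
By \eqref{b}, $\|\Xi(v)w\|\le C_N|w|_3$, and $\Xi$ is Lipschitz in $v$. We have $\bar B(v)\Xi(v)w=w+e$, where
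$$
e=-\int\Phi_{-\theta}\,d\Psi(u)(1-\Pi_N)\,d\Psi(u)^{-1}\Phi_\theta w\,d\theta .
$$
Now $d\Psi^{-1}={\rm id}-dK\,d\Psi^{-1}$, $(1-\Pi_N)\Phi_\theta w=0$, and $dK$ gains one derivative. Hence $|e|_3\le CN^{-1}|w|_3\le\frac18|w|_3$ for large $N$.

Let $z(\tau)=(1-\tau)x+\tau x'$. Since $O^5_R$ is compact in $h^4$, the vector $-\Lambda z+\bar Q(z)-\dot z$ is bounded in $h^3$ by a constant $C(R)$. We solve \eqref{ctr} with $y(0)=x$ and $\xi=-N^2\Xi(y)\Pi_N\rho$, where $\rho=y-z$. The control is switched off when $|\rho|_3$ reaches $\delta$, so it is bounded by a constant. Until then, by \eqref{feed}, the process $S=|\rho|_3^2$ satisfies
$$
dS\le\big(C+(C-N^2)S\big)d\tau+dM,\qquad d\langle M\rangle\le CS\,d\tau ,
$$
where $M$ is a martingale. For large $N$ the drift of $S^2$ is thus at most $CS-N^2S^2\le C'N^{-2}$. As $S(0)=0$,
$$
\PP\{\sup_{\tau\le1}|\rho|_3\ge\delta\}\le C'N^{-2}\delta^{-4}.
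$$
Fix $N$ so that this is at most $\frac12$. By \eqref{girs}, the solution of \eqref{tr} stays at distance less than $\delta$ from $z(\tau)$, $\tau\le1$, with probability at least $q=q(R,\delta)>0$. On this event it coincides with the solution of \eqref{eff}. \qed

\subsection{Control through the triads}
From now on we truncate outside the ball $D_0=O^3_r$, where $r\le r_0$ is small. Let $b_*=|b_1|\wedge|b_{-1}|$. In the rest of the paper we use no lower bounds for the other coefficients $b_s$.

For $z\in\C$ denote $p(z)=(iz,0,0,\dots)$. This constant vector field is the Hamiltonian field of the function $u\mapsto\Re(\bar zu_1)$. Since $\Psi$ and the rotations preserve the Poisson structure,
$$
\Phi_{-\theta}\,d\Psi(u)\,p(z)=X_{\Re(\bar z\,U\circ\Phi_\theta)}(v),\qquad u=\Psi^{-1}(\Phi_\theta v).
$$
Take any $\zeta\in\C^N$ and choose $\xi(\theta)=b^{-1}p\big(\sum_j\bar\zeta_je^{i(\theta_j-\theta_{j-1})}\big)$. Integrating in $\theta$ we get
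\be\label{ham}
\bar B(v)\xi=X_F(v),\qquad F=\Re\sum_{j=1}^N\zeta_jf_j,\qquad\|\xi\|\le b_*^{-1}\sum|\zeta_j| .
\ee

\begin{lemma}\label{l_ctr}
If $r$ is small enough, then for each $N$ there are real-linear operators $E_N(v):\Pi_Nh^3\to h^3$, Lipschitz in $v\in O^3_r$ and of norm at most $\frac18$, with the following property. If $\min_{j\le N}|v_j|\ge\eps$, $0<\eps\le1$, and $w\in\Pi_Nh^3$, then there is a control $\Xi_N(v)w$, continuous in $(v,w)$, such that
$$
\bar B(v)\,\Xi_N(v)w=w+E_N(v)w,\qquad\|\Xi_N(v)w\|\le CN^2\eps^{-2}|w|_3 .
$$
\end{lemma}
\begin{proof}
Define $\eta_N,\dots,\eta_1\in\C$ by the recursion
$$
\eta_{N+1}=0,\qquad\eta_l+\bar\eta_{l+1}=iv_l\bar w_l/l .
$$
Then $|\eta_j|\le\sum_{l\ge j}|v_l||w_l|/l$, so that
$$
\sum_j|\eta_j|\le\sum_l|v_l||w_l|\le|v|_3|w|_3 .
$$
We use \eqref{ham} with the numbers $\zeta_j=\eta_j/f_j(v)$. By Lemma~\ref{l_triad}, $|f_j(v)|\ge\frac12N^{-2}\eps^2$, which gives the bound for the control. The same lemma shows that
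$$
\frac{df_j}{f_j}=\frac{dv_j}{v_j}+\frac{d\bar v_{j-1}}{\bar v_{j-1}}+\sum_l\frac{g_{jl}}{g_j}\,d|v_l|^2 ,
$$
where the second term is absent if $j=1$. So at the point $v$
$$
dF=\Re\sum_{l\le N}(\eta_l+\bar\eta_{l+1})\frac{dv_l}{v_l}+\sum_{l\ge1}\omega_l\,d|v_l|^2,\qquad
\omega_l=\Re\sum_{j\le N}\frac{\eta_jg_{jl}}{g_j}.
$$
The first sum equals $\Re\sum(i\bar w_l/l)\,dv_l$ and contributes exactly $w$ to $X_F(v)$. The second contributes the vector
$$
E_N(v)w:=(2il\,\omega_lv_l,\ l\ge1).
$$
This formula makes sense, and is Lipschitz in $v$, in the whole ball. Since $|\omega_l|\le Cl^{-2}|v|_3|w|_3$, we have $|E_N(v)w|_3\le Cr^2|w|_3$, with $C$ independent of $N$.
\end{proof}

\subsection{The amplitudes are rarely small}
Let $x(\tau)$ solve \eqref{tr} with $|x(0)|_3<r/2$. Denote by $\sigma_0$ the minimum of $1$ and the first time when $|x|_3=r/2$.

\begin{lemma}\label{l_small}
If $r$ is small enough, then for all $N\ge2$ and uniformly in $x(0)$,
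$$
\E\meas\{\tau\le\sigma_0:\ \min_{j\le N}|x_j(\tau)|<N^{-4N}\}\le CN^{-3}.
$$
\end{lemma}
\begin{proof}
Before $\sigma_0$ we have $dx_j=(-j^2x_j+\bar Q_j(x))\,d\tau+dM_j$. The complex martingale $M_j$ has the brackets $d\langle M_j,\bar M_j\rangle=\alpha_j(x)\,d\tau$ and $d\langle M_j,M_j\rangle=\gamma_j(x)\,d\tau$, where, with $B_{js}=(Be_s)_j$,
$$
\alpha_j(v)=\int\sum_s|B_{js}(\Phi_\theta v)|^2d\theta,\qquad
\gamma_j(v)=\int e^{-2i\theta_j}\sum_sB_{js}(\Phi_\theta v)^2d\theta .
$$
We claim that in $O^3_r$
\be\label{three}
|\bar Q_j(v)|\le Cj|v_j|,\qquad|\gamma_j(v)|\le C|v_j|^2,\qquad\alpha_j(v)\ge cj^{-2}|v_{j-1}|^2 .
\ee
By equivariance $\bar Q_j$ vanishes when $v_j=0$. So the first bound follows from the Lipschitz property of $\bar Q:O^3_r\to h^2$.

Next, a rotation of $v_j$ by an angle $\phi$ multiplies $\gamma_j$ by $e^{2i\phi}$. So $\gamma_j$, as a function of $v_j$, vanishes at $v_j=0$ together with its differential. Its second differential on $h^3$ has norm at most $Cj^{-6}$, while $|e_{\pm j}|_3=j^3$. This gives the second bound.

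Finally, $|(\bar B(v)\xi)_j|^2\le\alpha_j(v)\|\xi\|^2$ by the Cauchy--Schwarz inequality. Taking $F=\Re f_j$ in \eqref{ham}, we get $\alpha_j\ge b_*^2j^2|\nabla_j\Re f_j|^2$. By Lemma~\ref{l_triad}, for small $r$,
$$
|\nabla_j\Re f_j|\ge c_j|v_{j-1}|\big(|g_j|-2|v_j|^2|g_{jj}|\big)\ge\tfrac14j^{-2}|v_{j-1}| .
$$
This proves \eqref{three}.

Now apply Ito's formula to $\vp(x_j)$, where $\vp(z)=\log(|z|^2+\eps^2)$ and $0<\eps\le1$. We have
$$
|\vp_z|\le|z|^{-1},\qquad|\vp_{zz}|\le|z|^{-2},\qquad\vp_{z\bar z}=\frac{\eps^2}{(|z|^2+\eps^2)^2}.
$$
By the first two bounds in \eqref{three}, the drift of $\vp(x_j)$ is at least $\alpha_j\vp_{z\bar z}-Cj^2$. The oscillation of $\vp$ in the unit disc is at most $\log(2/\eps^2)$. Hence
\be\label{occ}
\E\int_0^{\sigma_0}\alpha_j(x)\,{\bf 1}_{\{|x_j|\le\eps\}}\,d\tau\le C\eps^2\big(j^2+\log\eps^{-1}\big).
\ee
We use this with $\eps=N^{-4j}$, $j\le N$. Together with the third bound in \eqref{three} it shows that the set of times $\tau\le\sigma_0$ when
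$$
|x_j|<N^{-4j}\quad\text{and}\quad|x_{j-1}|\ge N^{-4(j-1)}
$$
has expected measure at most $Cj^2N^{-8}(j^2+j\log N)\le CN^{-4}$. Recall that $x_0=1$ by our agreement. So if $\min_{j\le N}|x_j|<N^{-4N}$, then these two inequalities hold for some $j\le N$. Summation over $j$ completes the proof.
\end{proof}

\subsection{Proof of Lemma~\ref{l_loc}}
Fix $r$ as in the last two lemmas. For $n\ge n_0$ set
$$
N_n=2^n,\qquad\ell_n=N_n^{-1/2},\qquad\eps_n=N_n^{-4N_n},\qquad t_0=\sum_{n\ge n_0}\ell_n .
$$
We take $n_0$ so large that $t_0\le1$ and $\eps_{n_0}\le r$. Split $[0,t_0)$ into consecutive intervals $\Delta_n$, closed on the left, of lengths $\ell_n$. For $\tau\in\Delta_n$ we put $N(\tau)=N_n$.

Let $x(0),y(0)\in O^3_\delta$, where $\delta<r/2$ and $d=|x(0)-y(0)|_3>0$. Let $x(\tau)$ solve \eqref{tr}. The drift of $|x|_3^2$ is bounded above by a constant, so
\be\label{exit}
\PP\{\sup_{\tau\le t_0}|x(\tau)|_3\ge r/2\}\le4(\delta^2+Ct_0)/r^2=:p .
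\ee
For $\tau\in\Delta_n$ let $\chi(\tau)=1$ if $\min_{j\le N_n}|x_j(\tau)|\ge\eps_n$, and $\chi(\tau)=0$ otherwise. Denote by ${\cal E}_1$ the event that $|x|_3<r/2$ on $[0,t_0]$ and $\int_{\Delta_n}\chi\,d\tau\ge\ell_n/2$ for all $n\ge n_0$. By \eqref{exit}, Lemma~\ref{l_small} and Chebyshev's inequality,
\be\label{E1}
\PP({\cal E}_1^c)\le p+C\sum_{n\ge n_0}N_n^{-3}\ell_n^{-1}\le p+C2^{-n_0}.
\ee

{\it The coupled process.} Let $y$ solve \eqref{tr}, with the same noise as $x$ and with the additional drift
$$
-\chi N^2\big(\Pi_N\rho+E_N(\pi y)\Pi_N\rho\big),\qquad\rho=y-x,\quad N=N(\tau).
$$
On each $\Delta_n$ this drift is locally Lipschitz in $y$ and has linear growth, so $y$ is well defined. The drift is switched off at the time $\sigma$, equal to the minimum of $t_0$ and the first moment when
$$
|x|_3\ge r/2\qquad\text{or}\qquad|\rho|_3^2\ge C_1d\,e^{-N(\tau)^{3/2}/6}.
$$
The constant $C_1=C_1(n_0)$ is specified below.

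Since $\log\eps_n^{-1}=4N_n\log N_n=o(N_n^{3/2})$, we can choose $\delta$, depending on $n_0$, so small that $|\rho|_3\le\eps_n/2$ for all $n$ and all $\tau\in\Delta_n$, $\tau<\sigma$. If in addition $\chi(\tau)=1$, then $y\in O^3_r$ and $\min_{j\le N_n}|y_j|\ge\eps_n/2$. By Lemma~\ref{l_ctr}, $y$ therefore solves \eqref{ctr} with
$$
\xi=-{\bf 1}_{\{\tau<\sigma\}}\,\chi N^2\,\Xi_N(y)\Pi_N\rho ,
$$
and a.s.
\be\label{cost}
\int_0^{t_0}\|\xi\|^2d\tau\le CC_1d\sum_{n\ge n_0}N_n^8\,\eps_n^{-4}\,e^{-N_n^{3/2}/6}=C_2(n_0)\,d .
\ee
The additional drift is bounded in $h^3$, so $y$ is continuous on $[0,t_0]$.

{\it Coalescence.} By \eqref{feed} and the Lipschitz property of $\bar B$, there is a constant $C_0$, independent of $n_0$, such that the process
$$
S(\tau)=|\rho(\tau)|_3^2\exp\Big(\int_0^\tau\chi N^2\,ds-C_0\tau\Big),
$$
stopped at $\sigma$, is a non-negative local supermartingale on $[0,t_0)$. As $S(0)=d^2$, the event ${\cal E}_2=\{\sup S<d\}$ has probability at least $1-d$.

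Consider the event ${\cal E}_1\cap{\cal E}_2$. For $\tau\in\Delta_n$ with $n>n_0$,
$$
\int_0^\tau\chi N^2ds\ge\tfrac12N_{n-1}^2\ell_{n-1}\ge N_n^{3/2}/6 .
$$
Set $C_1=\exp(C_0+N_{n_0}^{3/2})$. Then $|\rho(\tau)|_3^2<C_1d\,e^{-N(\tau)^{3/2}/6}$ for all $\tau\le\sigma$, $\tau<t_0$, including those in $\Delta_{n_0}$. Hence $\sigma=t_0$ on this event. Letting $\tau\to t_0$ we see that there $y(t_0)=x(t_0)$.

{\it Conclusion.} By \eqref{girs} and \eqref{cost}, the law of $y(t_0)$ differs in variation by at most $(e^{C_2d}-1)^{1/2}$ from the law at time $t_0$ of the solution of \eqref{tr} issued from $y(0)$. By \eqref{exit}, passing from \eqref{tr} to \eqref{eff} changes each of the two laws by at most $p$. Together with \eqref{E1} this gives, for smooth $x(0)$ and $y(0)$,
$$
\|\cP_{t_0}(x(0),\cdot)-\cP_{t_0}(y(0),\cdot)\|_\var\le3p+C2^{-n_0}+d+(e^{C_2d}-1)^{1/2}.
$$
Here $d\le2\delta$, and $t_0\to0$ as $n_0\to\infty$. We fix $n_0$ large and then take $\delta$ small, so that the right-hand side is at most $\frac12$. This proves Lemma~\ref{l_loc}, and with it Lemma~\ref{l_main}. \qed

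\begin{thebibliography}{GMR}
\bibitem[BKS]{BKS} O.~Butkovsky, A.~Kulik, M.~Scheutzow, \emph{Generalized couplings and ergodic rates for SPDEs and other Markov models}, Ann. Appl. Probab. 30 (2020).
\bibitem[DZ]{DZ} G.~Da Prato, J.~Zabczyk, \emph{Stochastic Equations in Infinite Dimensions}, Cambridge Univ. Press, 1992.
\bibitem[GMR]{GMR} N.~Glatt-Holtz, V.~Martinez, G.~Richards, \emph{On the long-time statistical behavior of smooth solutions of the weakly damped, stochastically-driven KdV equation}, preprint (2021).
\bibitem[HM]{HM} M.~Hairer, J.~Mattingly, \emph{Ergodicity of the 2D Navier--Stokes equations with degenerate stochastic forcing}, Ann. of Math. 164 (2006).
\bibitem[HMS]{HMS} M.~Hairer, J.~Mattingly, M.~Scheutzow, \emph{Asymptotic coupling and a general form of Harris' theorem with applications to stochastic delay equations}, Probab. Theory Related Fields 149 (2011).
\bibitem[HK14]{HK14} G.~Huang, S.~Kuksin, \emph{The KdV equation under periodic boundary conditions and its perturbations}, Nonlinearity 27 (2014).
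\bibitem[HK24]{HK24} G.~Huang, S.~Kuksin, \emph{On averaging and mixing for stochastic PDEs}, J. Dynam. Differential Equations 36 (2024).
\bibitem[HKP]{HKP} G.~Huang, S.~Kuksin, A.~Piatnitski, \emph{Averaging for stochastic perturbations of integrable systems}, J. Dynam. Differential Equations 37 (2025).
\bibitem[JS]{JS} J.~Jacod, A.~Shiryaev, \emph{Limit Theorems for Stochastic Processes}, 2nd ed., Springer, 2003.
\bibitem[KMT]{KMT} T.~Kappeler, C.~M\"ohr, P.~Topalov, \emph{Birkhoff coordinates for KdV on phase spaces of distributions}, Selecta Math. 11 (2005).
\bibitem[KaP]{KaP} T.~Kappeler, J.~P\"oschel, \emph{KdV \& KAM}, Springer, 2003.
\bibitem[KST]{KST} T.~Kappeler, B.~Schaad, P.~Topalov, \emph{Qualitative features of periodic solutions of KdV}, Comm. Partial Differential Equations 38 (2013).
\bibitem[Kh]{Kh} R.~Khasminskii, \emph{On the averaging principle for Ito stochastic differential equations}, Kybernetika 4 (1968).
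\bibitem[K10]{K10} S.~Kuksin, \emph{Damped-driven KdV and effective equations for long-time behaviour of its solutions}, Geom. Funct. Anal. 20 (2010).
\bibitem[KM]{KM} S.~Kuksin, A.~Maiocchi, \emph{The limit of small Rossby numbers for randomly forced quasi-geostrophic equation on $\beta$-plane}, Nonlinearity 28 (2015).
\bibitem[KPe]{KPe} S.~Kuksin, G.~Perelman, \emph{Vey theorem in infinite dimensions and its application to KdV}, Discrete Contin. Dyn. Syst. 27 (2010).
\bibitem[KPi]{KPi} S.~Kuksin, A.~Piatnitski, \emph{Khasminskii--Whitham averaging for randomly perturbed KdV equation}, J. Math. Pures Appl. 89 (2008).
\bibitem[KS]{KS} S.~Kuksin, A.~Shirikyan, \emph{Mathematics of Two-Dimensional Turbulence}, Cambridge Univ. Press, 2012.
\bibitem[LR]{LR} G.~Lebeau, L.~Robbiano, \emph{Contr\^ole exact de l'\'equation de la chaleur}, Comm. Partial Differential Equations 20 (1995).
\bibitem[LiR]{LiR} W.~Liu, M.~R\"ockner, \emph{Stochastic Partial Differential Equations: An Introduction}, Springer, 2015.
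\bibitem[O]{O} C.~Odasso, \emph{Exponential mixing for stochastic PDEs: the non-additive case}, Probab. Theory Related Fields 140 (2008).
\bibitem[SW]{SW} A.-S.~Sznitman, K.~Widmayer, \emph{An effective energy-enstrophy diffusion process with a condensation bound}, arXiv:2602.15810.
\end{thebibliography}
\end{document}
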